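# The collapse transition of the planar self-attracting random walk: exact critical point and critical exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weight an $n$-step planar random walk by $e^{\zeta B_n/n}$, where $B_n$ is its number of self-intersections. For every symmetric finite-range walk we prove a sharp transition from diffusion to collapse and give a variational formula for the critical point. For simple random walk we solve the variational problem. The critical point is exactly one quarter of the mass of the Townes soliton, and the transition is of second order. At the critical point the walk has diameter $n^{1/4+o(1)}$.

## 1. Introduction

Let $(S_n)$ be a symmetric finite-range random walk whose steps generate $\mathbb Z^2$. Write $p(x,y)$ for its kernel, $P$ for its transition operator and $\Gamma$ for its covariance. For $\zeta>0$ put

$$B_n=\sum_{1\le j<k\le n}\mathbf 1\{S_j=S_k\},\qquad Z_n(\zeta)=\mathbb E\,e^{\zeta B_n/n},\qquad d\mathbb P_{n,\zeta}=\frac{e^{\zeta B_n/n}}{Z_n(\zeta)}\,d\mathbb P,$$

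and $\bar B_n=B_n-\mathbb EB_n$.

Let $\kappa$ be the best constant in the Gagliardo–Nirenberg inequality $\|f\|_4\le\kappa\|\nabla f\|_2^{1/2}\|f\|_2^{1/2}$ on $\mathbb R^2$. It is attained by the Townes soliton $Q$, the positive radial decaying solution of $\Delta Q-Q+Q^3=0$. By [W, Kwo],

$$\|\nabla Q\|_2^2=\|Q\|_2^2=\tfrac12\|Q\|_4^4=2\kappa^{-4}.$$

### Previous results

- Brydges and Slade [BrS] proved that for simple random walk and small $\zeta$ the polymer is diffusive and converges to the attractive Edwards model.
- Bolthausen and Schmock [BoS] proved collapse of the continuous-time model under sufficiently strong attraction.
- Let $\gamma$ be the renormalized self-intersection local time of planar Brownian motion on $[0,1]$. Bass and Chen [BC] proved that $\mathbb Ee^{a\gamma}$ is finite for $a<\kappa^{-4}$ and infinite for $a>\kappa^{-4}$.
- Bass, Chen and Rosen [BCR, Theorem 1.1] proved, for strongly aperiodic walks and $1\ll b_n\ll n$, that
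$$\log\mathbb P(\bar B_n\ge nb_n)\sim-\zeta_*b_n,\qquad \zeta_*:=\sqrt{\det\Gamma}\,\kappa^{-4}.\tag{1.1}$$

The last paper also gives walks whose critical point is smaller than the Brownian value $\zeta_*$. It states the determination of the critical point as an open problem. I know of no later determination, and of no result on the critical polymer.

### New results

Let $\nu$ be a finitely supported symmetric probability measure on $\mathbb Z^2\times\mathbb Z^2$, with marginal $\mu$. Define

$$I(\nu)=\sum_{x,y}\nu(x,y)\log\frac{\nu(x,y)}{\mu(x)p(x,y)},\qquad N(\nu)=\sum_x\mu(x)^2,$$

$$\zeta_c=\inf_\nu\frac{2I(\nu)}{N(\nu)},\qquad F(\zeta)=\sup_\nu\Big\{\frac\zeta2N(\nu)-I(\nu)\Big\}.$$

**Theorem 1 (sharp transition).** We have $0<\zeta_c\le\zeta_*$ and $n^{-1}\log Z_n(\zeta)\to F(\zeta)$.

1. If $\zeta<\zeta_c$, then $\sup_n\mathbb Ee^{\zeta\bar B_n/n}<\infty$ and $\mathbb E_{n,\zeta}|S_n|^2\asymp n$. For simple random walk, $\sqrt{2/n}\,S_{\lfloor n\cdot\rfloor}$ converges under $\mathbb P_{n,\zeta}$ to Wiener measure weighted by $e^{2\zeta\gamma}/\mathbb Ee^{2\zeta\gamma}$.
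2. If $\zeta>\zeta_c$, then $F(\zeta)>0$ and $\sup_n\mathbb E_{n,\zeta}e^{a|S_n|}<\infty$ for some $a>0$.

Given (1.1), Theorem 1 is the easier part of the paper. The main results are the next two.

**Theorem 2 (exact critical point).** For simple random walk,

$$\zeta_c=\tfrac12\kappa^{-4}=\tfrac14\|Q\|_2^2=2.925\ldots$$

More precisely, there is $c_0>0$ such that $I(\nu)\ge\frac14\kappa^{-4}N(\nu)+c_0N(\nu)^2$ for every $\nu$. Moreover $F(\zeta)\asymp(\zeta-\zeta_c)^2$ as $\zeta\downarrow\zeta_c$.

**Theorem 3 (critical exponents).** For simple random walk and $\zeta=\zeta_c+O(n^{-1/2})$,

$$Z_n(\zeta)=n^{\frac34+\frac{\zeta_c}{2\pi}+o(1)}.$$

In $\mathbb P_{n,\zeta}$-probability, $\max_{k\le n}|S_k|=n^{1/4+o(1)}$ and $B_n=n^{3/2+o(1)}$.

The proof also settles the borderline case of the Bass–Chen theorem.

**Corollary 4.** $\mathbb E\exp(\kappa^{-4}\gamma)=\infty$.

Theorem 2 is not a universality statement. Simple random walk observed at even times has the same $\zeta_*$, yet $\nu=\delta_{(0,0)}$ shows that its critical point is at most $2\log4=2.77\ldots$ The proof must therefore exclude collapse at every scale, including the lattice scale. This is why explicit constants matter in Section 3.

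Throughout, $c$ and $C$ are positive constants that may change from line to line.

## 2. Variational formulas

For a potential $v$ and a finite set $D$, let $T=e^{v/2}Pe^{v/2}$. Let $T_D$ be its restriction to $D$, and put $\Lambda_D(v)=\log\|T_D\|$. Then

$$\Lambda_D(v)=\max_{u\ge0}\log\frac{\langle u,Pu\rangle}{\sum e^{-v}u^2}=\max_\nu\{\langle v,\mu\rangle-I(\nu)\},\tag{2.1}$$

where $u$ and $\mu$ are supported in $D$. If $u$ attains the first maximum, then $\nu_u(x,y)\propto u(x)p(x,y)u(y)$ attains the second.

Indeed, such a $u$ satisfies $Pu=e^{\Lambda_D-v}u$ on $D$, so $I(\nu_u)=\sum\mu\log(u/Pu)=\langle v,\mu\rangle-\Lambda_D$. For general $\nu$, Jensen's inequality gives $\langle v,\mu\rangle-I(\nu)\le\log\langle\sqrt\mu,T\sqrt\mu\rangle\le\Lambda_D$.

It follows that $F=\sup_DF_D$, where

$$F_D(\zeta)=\max_v\Big\{\Lambda_D(v)-\frac{\|v\|_2^2}{2\zeta}\Big\}=\max_{\operatorname{supp}\mu\subset D}\Big\{\frac\zeta2N-I\Big\}.\tag{2.2}$$

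Every maximizing $v$ has the form $\zeta\mu$.

Let $\psi\ge0$ be a Schwartz function with $\|\psi\|_2=1$. Take $u(x)=R^{-1}\psi(x/R)$ and $v=\zeta u^2$, and let $D\uparrow\mathbb Z^2$. Taylor expansion gives

$$F(\zeta)\ge\frac1{2R^2}\Big(\zeta\int\psi^4-\int\nabla\psi\cdot\Gamma\nabla\psi\Big)-O(R^{-4}),\tag{2.3}$$

uniformly for bounded $\zeta$. Choose $\psi\propto Q(\Gamma^{-1/2}\cdot)$. We obtain $F\ge0$, $\zeta_c\le\zeta_*$, and $F(\zeta)\ge c(\zeta-\zeta_*)^2$ for $\zeta_*\le\zeta\le\zeta_*+1$.

## 3. Proof of Theorem 2

In this section the walk is simple, so $\zeta_*=\frac12\kappa^{-4}$. We turn $\nu$ into a density on $\mathbb R^2$ whose Fisher information is controlled by $I(\nu)$, with a remainder. The remainder pays for the difference between the lattice and continuum $L^2$ norms.

Rotate and rescale the lattice. The walk then lives on the *even* sites of $\mathbb Z^2$, those with $x_1+x_2$ even, and has steps $\varepsilon\in\{\pm1\}^2$. Its edges correspond bijectively to their midpoints $e\in(\mathbb Z+\frac12)^2$. Let $w(e)$ be the total $\nu$-mass of the two orientations of $e$, so that $\sum w=1$.

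### 3.1. An upper bound for $N$

Let $D$ be the set of even sites of $[-m,m]^2$, and let $(u,v)$ be a maximizing pair in (2.1)–(2.2). Fix the point $o=(\frac12,\frac12)$.

Consider reflection in a line $x_i=j$ with $j\in\mathbb Z$. For each pair of mirror sites, exchange the values of $(u,v)$ if $u$ is strictly larger at the site farther from $o$. This *polarization* keeps the support of $u$ in $D$, and it preserves $\|v\|_2$ and $\sum e^{-v}u^2$. It does not decrease $\langle u,Pu\rangle$: no edge has endpoints strictly on opposite sides of the line, so the rearrangement inequality applies to each edge together with its mirror image.

A nontrivial polarization strictly decreases $\sum u(x)|x-o|^2$, and there are only finitely many rearrangements. So some maximizing pair is fixed by all polarizations. For the corresponding $\nu=\nu_u$ we shall prove

$$I\ge\tfrac12\zeta_*N+c_0N^2,\tag{3.1}$$

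with $c_0$ an absolute constant.

This implies Theorem 2. It gives $F(\zeta)\le(\zeta-\zeta_*)_+^2/(16c_0)$, and Section 2 gives the matching lower bound. Taking $\zeta=\zeta_*+4c_0N(\nu)$ in the upper bound then yields (3.1) for every $\nu$.

For $x\in\mathbb Z^2$ of either parity, write

$$w(x+\varepsilon/2)=a_x+b_x\varepsilon_1+c_x\varepsilon_2+d_x\varepsilon_1\varepsilon_2 .$$

At an even site, $\mu(x)=2a_x$ and $w(x+\varepsilon/2)\propto u(x)u(x+\varepsilon)$. By polarization, $b_x+d_x$ and $b_x-d_x$ have the same weak sign, and so do $c_x\pm d_x$. Hence $|d_x|\le\min(|b_x|,|c_x|)$ at even sites.

Put $z_i=\sin^2(k_i/2)$ and $[f]=(2\pi)^{-2}\int_{[-\pi,\pi]^2}f\,|\hat w|^2\,dk$. Each point $e$ is a corner of two even unit squares, and each pair of neighbouring points is a side of exactly one. Parseval's identity therefore gives

$$\sum_{\rm even}(a^2+b^2+c^2+d^2)=\tfrac12[1],\qquad\sum_{\rm even}(b^2+c^2+2d^2)=\tfrac12[z_1+z_2],\qquad\sum_{\rm all}d^2=[z_1z_2].$$

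Thus $N/2=2\sum_{\rm even}a^2=[1-z_1-z_2]+2\sum_{\rm even}d^2$. The sum $\sum_{\rm even}d^2$ is at most $\frac18[z_1+z_2]$, and also at most $[z_1z_2]$. Averaging these two bounds with weights $\frac34$ and $\frac14$ gives

$$N/2\le\big[1-\tfrac{13}{16}(z_1+z_2)+\tfrac12z_1z_2\big].\tag{3.2}$$

### 3.2. Three lemmas

Let $\beta=\mathbf 1_{[-1/2,1/2]}^{*3}$ be the quadratic B-spline. Let $\beta_s$ be its convolution with the centred Gaussian of variance $s$. The function

$$h(a,b)=a\log\frac{2a}{a+b}+b\log\frac{2b}{a+b}$$

is convex and homogeneous of degree one, hence subadditive.

**Lemma 3.1.** Let $w\ge0$ be nonzero and finitely supported on $\mathbb Z+\frac12$, and let $f=\sum_ew(e)\beta(\cdot-e)$. Then

$$\mathcal E(w):=\frac12\sum_{i\in\mathbb Z}h\big(w(i-\tfrac12),w(i+\tfrac12)\big)\ \ge\ \frac18\int\frac{f'^2}f+\frac{21}{512}\,\frac{(\int f'^2)^2}{\int f^3}.$$

*Proof.* On the interval $[i,i+1]$, write the variable as $i+s$ and abbreviate $w=w(i+\frac12)$. Let $p$ and $q$ be the averages of $w$ with its left and right neighbour. Then $p,q\ge w/2$. In this proof $\sum$ runs over the intervals. Cancellation between adjacent intervals gives

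$$\sum\big(p^j(w-p)+q^j(w-q)\big)=0\qquad(j=0,1,2).\tag{3.3}$$

On each interval $f=f_0+f_1$ and $f'=g_0+g_1$, where

$$f_0=(1-s)\big((1-s)p+sw\big),\qquad g_0=2(1-s)(w-p),$$
$$f_1=s\big((1-s)w+sq\big),\qquad g_1=2s(q-w).$$

(This splitting comes from the Skorokhod embedding of simple random walk.) We have $\int_0^1g_0^2/f_0=4\big(w\log(w/p)-(w-p)\big)$, and similarly for $g_1,f_1,q$. By (3.3), $\int(g_0^2/f_0+g_1^2/f_1)=8\mathcal E(w)$. Hence, by Cauchy–Schwarz,

$$8\mathcal E(w)-\int\frac{f'^2}f=\int\frac{(g_0f_1-g_1f_0)^2}{f_0f_1f}\ge\frac{\big(\int(g_0f_1-g_1f_0)\big)^2}{\int f_0f_1f}.\tag{3.4}$$

Now $g_0f_1-g_1f_0=2s(1-s)(w^2-pq)$, while (3.3) gives $\int f'^2=\frac43\sum(w^2-pq)$. So the last numerator in (3.4) equals $\frac1{16}(\int f'^2)^2$.

For the denominator, direct integration gives

$$420\int f_0f_1f=\sum\big(10w(p^2+q^2)+4pq(p+q)+12w^2(p+q)+12pqw+6w^3\big),$$
$$420\int f^3=\sum\big(60(p^3+q^3)+60w(p^2+q^2)+12pq(p+q)+48w^2(p+q)+36pqw+24w^3\big).$$

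Use $pq(p+q)\le p^3+q^3$ and $2pq\le p^2+q^2$, and then (3.3) with $j=2$:

$$420\int(4f^3-21f_0f_1f)\ge\sum\sum_{r=p,q}(204r^3-24wr^2-60w^2r-15w^3)=\sum\sum_{r=p,q}15w(2r-w)(6r+w).$$

This is nonnegative. So $\int f_0f_1f\le\frac4{21}\int f^3$, and (3.4) proves the lemma. ∎

**Fix $t=1/20$.** Write $H$ for entropy and $\mathcal I$ for mutual information. The next lemma is a strong data-processing inequality in the sense of Ahlswede and Gács [AG].

**Lemma 3.2.** Let $(\varepsilon_1,\varepsilon_2)$ have any law on $\{\pm1\}^2$. Let $\xi_2$ be $\varepsilon_2/2$ plus an independent variable with density $\beta_t$. Then $\mathcal I(\varepsilon_1;\xi_2)\le\frac12\mathcal I(\varepsilon_1;\varepsilon_2)$.

*Proof.* Write $\beta_s(y\mp\frac12)=\varphi_s(y)(1\pm r_s(y))$, where $\varphi_s$ is an even density and $r_s$ is odd. Put $\eta_s=\int r_s^2\varphi_s$. We first show that $\eta_t\le\frac12$.

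The density $\varphi_0$ equals $\frac12-\frac14y^2$ on $[0,1]$ and $\frac14(2-y)^2$ on $[1,2]$. Also,

$$1-\eta_0=2\int_0^1\frac{(\frac12+y-y^2)(1-y)^2}{1-y^2/2}\,dy\ge2\int_0^1(\tfrac12+y-y^2)(1-y)^2(1+\tfrac12y^2)\,dy=\frac{16}{35}.$$

Let $\tau(y)=\int_y^\infty z\varphi_0(z)\,dz$. The bound $(g(y)-g(y'))^2\le(y-y')\int_{y'}^yg'^2$ gives $\operatorname{Var}_{\varphi_0}g\le\int g'^2\tau$. The even function $\tau$ equals $\frac7{24}-\frac14y^2+\frac1{16}y^4$ on $[0,1]$ and $\frac16(2-y)^3-\frac1{16}(2-y)^4$ on $[1,2]$. Hence $\tau\le\frac7{12}\varphi_0$.

Poincaré constants are subadditive under convolution, so that of $\varphi_s$ is at most $\frac7{12}+s$. The heat equation gives

$$\frac{d\eta_s}{ds}=-\int r_s'^2\varphi_s\le-\frac{\eta_s}{\frac7{12}+s}.$$

Therefore $\eta_t\le\frac{19}{35}\cdot\frac{7/12}{7/12+1/20}=\frac12$.

If $\varepsilon_2$ has mean $m$, then $\xi_2$ has density $\varphi_t(1+mr_t)$. The second derivative of $-H(\xi_2)$ in $m$ is

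$$\int\frac{r_t^2\varphi_t}{1+mr_t}=\int\frac{r_t^2\varphi_t}{1-m^2r_t^2}\le\frac1{2(1-m^2)}.$$

The second derivative of $-H(\varepsilon_2)$ is $1/(1-m^2)$. So $H(\xi_2)-\frac12H(\varepsilon_2)$ is convex in $m$. Jensen's inequality, applied to $m=\mathbb E[\varepsilon_2\mid\varepsilon_1]$, gives the claim. ∎

For a probability density $\rho$ on $\mathbb R^2$ put

$$J_i=\frac18\int\frac{(\partial_i\rho)^2}\rho,\qquad U_i=\int(\partial_i\rho)^2,\qquad Y=\int\rho^3.$$

The Gagliardo–Nirenberg inequality for $\sqrt\rho$ reads

$$J_1+J_2\ge\zeta_*\int\rho^2.\tag{3.5}$$

**Lemma 3.3.** We have $\zeta_*<2.94$. Every probability density in $H^1(\mathbb R^2)$ satisfies

$$U_1^2/Y\ge1.48\,\zeta_*\big(\tfrac32U_1-\tfrac12U_2\big).$$

*Proof.* The trial function $\operatorname{sech}|x|$ gives

$$\zeta_*\le\pi\log2\cdot\frac{2\log2+1}{4\log2-1}<2.94.$$

Let $U=U_1+U_2$, and use the measure $dk/(2\pi)^2$ in Fourier space. The sharp Hausdorff–Young inequality [Be] gives $Y\le\frac34(\int|\hat\rho|^{3/2})^2$. By Hölder's inequality with weight $a+|k|^2$,

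$$Y\le\tfrac34\big(a\|\rho\|_2^2+U\big)^{3/2}(8\pi a^2)^{-1/2}.$$

Taking $a=2U/\|\rho\|_2^2$ gives $Y^2\le\frac{243}{512\pi}\|\rho\|_2^4\,U$.

The sharp Nash inequality [CL] states that $\|\rho\|_2^4\le4U/(\pi j_1^2)$, where $j_1=3.8317\ldots$ is the first positive zero of the Bessel function of order one. Combining the two bounds gives $Y\le0.1145\,U$.

An area-preserving rescaling of the two axes improves this to $Y\le0.229\sqrt{U_1U_2}$. Finally, $1/0.229>1.48\cdot2.94$, and $U_1^{3/2}U_2^{-1/2}\ge\frac32U_1-\frac12U_2$ by convexity. ∎

### 3.3. A lower bound for $I$

Define the probability densities

$$\rho_{s,s'}(y)=\sum_ew(e)\,\beta_s(y_1-e_1)\,\beta_{s'}(y_2-e_2).$$

The restriction of $\rho_{0,t}$ to the horizontal line at height $y$ is the spline of Lemma 3.1, with weights $w^y(e_1)=\sum_{e_2}w(e)\beta_t(y-e_2)$.

For an even site $x$, let $\varepsilon$ have the law $\nu(x,x+\varepsilon)/\mu(x)$, and mark its entropies with the subscript $x$. The two columns $e_1=i\pm\frac12$ are partitioned by the unit squares centred at the even sites $(i,j)$. Subadditivity of $h$, followed by Lemma 3.2, gives

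$$\int\mathcal E(w^y)\,dy\le\sum_x\mu(x)\big(\log2-H_x(\varepsilon_1\mid\xi_2)\big)\le\sum_x\mu(x)\big(\log2-H_x(\varepsilon_1)+\tfrac12\mathcal I_x(\varepsilon_1;\varepsilon_2)\big)=:I_1 .$$

Define $I_2$ symmetrically. Then $I_1+I_2=\sum_x\mu(x)(\log4-H_x(\varepsilon))=I$.

By Lemma 3.1 and Cauchy–Schwarz in $y$,

$$I_1\ge J_1(\rho_{0,t})+\tfrac{21}{512}\,(U_1^2/Y)(\rho_{0,t}).$$

Next we smooth in the first coordinate. De Bruijn's identity, Cauchy–Schwarz and the relation $\int\rho^2\partial_1^2\log\rho=-2U_1$ give, for $\rho=\rho_{s,t}$,

$$\frac d{ds}J_1(\rho)=-\frac18\int\rho\,(\partial_1^2\log\rho)^2\le-\frac{U_1^2}{2Y}.$$

Integrate over $0<s<t$, add the corresponding bound for $I_2$, and apply (3.5) to $\rho_{t,t}$. We get

$$I\ge\zeta_*\int\rho_{t,t}^2+\frac{21}{512}\,\mathcal R(0)+\frac12\int_0^t\mathcal R(s)\,ds,\qquad \mathcal R(s):=\frac{U_1^2}Y(\rho_{s,t})+\frac{U_2^2}Y(\rho_{t,s}).\tag{3.6}$$

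Put $A_i=k_i^2$ and $\langle f\rangle=(2\pi)^{-2}\int_{\mathbb R^2}f\,|\hat\rho_{0,0}|^2\,dk$. For $s\le t$ we have $(A_1-A_2)(e^{-sA_1-tA_2}-e^{-tA_1-sA_2})\ge0$. So Lemma 3.3 gives

$$\mathcal R(s)\ge1.48\,\zeta_*\big\langle A_1e^{-sA_1-tA_2}+A_2e^{-tA_1-sA_2}\big\rangle .$$

Insert this in (3.6). Set $\alpha_i=1-e^{-tA_i}\in[0,A_i/20]$ and use $1.48\cdot\frac{21}{512}>0.06$. Then

$$\begin{aligned}I/\zeta_*&\ge\big\langle(1-\alpha_1)(1-\alpha_2)+0.74(\alpha_1+\alpha_2-2\alpha_1\alpha_2)+0.06\big(A_1(1-\alpha_2)+A_2(1-\alpha_1)\big)\big\rangle\\&\ge\big\langle1+0.047(A_1+A_2)-0.0072A_1A_2\big\rangle\\&\ge\big\langle(1+\tfrac3{64}A_1)(1+\tfrac3{64}A_2)-\tfrac{41}{4096}A_1A_2\big\rangle+\tfrac1{8000}\langle A_1+A_2\rangle .\end{aligned}\tag{3.7}$$

At the integers, the autocorrelations of $\beta$ and $\beta'$ are $(1,26,66,26,1)/120$ and $(-1,-2,6,-2,-1)/6$. So a bracket $\langle\cdot\rangle$ becomes a bracket $[\cdot]$ under the substitutions, in each coordinate,

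$$1\mapsto1-z_i+\tfrac2{15}z_i^2,\qquad A_i\mapsto4z_i-\tfrac83z_i^2\in[0,4z_i].$$

In particular, $1+\frac3{64}A_i\mapsto1-\frac{13}{16}z_i+\frac1{120}z_i^2$. The first bracket in the last line of (3.7) is therefore at least

$$\big[(1-\tfrac{13}{16}z_1)(1-\tfrac{13}{16}z_2)-\tfrac{41}{256}z_1z_2\big]=\big[1-\tfrac{13}{16}(z_1+z_2)+\tfrac12z_1z_2\big]\ge N/2,$$

where the last step is (3.2).

For the second bracket, Nash's inequality gives $\langle A_1+A_2\rangle\ge\langle1\rangle^2$, and $\langle1\rangle\ge(\frac2{15})^2[1]\ge(\frac2{15})^2N/2$. This proves (3.1), and with it Theorem 2. ∎

## 4. Proof of Theorem 1

We return to the original coordinates and to a general walk.

### 4.1. The Gaussian representation

We use the Hubbard–Stratonovich transformation. Let the integer $r_0$ bound the step length, and work on the discrete torus of side $L=8r_0n$. Under $\mathbf P$, let the variables $V(x)$ be independent centred Gaussians of variance $\zeta/n$.

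Let $T=e^{V/2}Pe^{V/2}$ and $\Lambda=\log\|T\|$. Give a path $(x_1,\dots,x_m)$ on the torus the weight $\prod_j p(x_j,x_{j+1})\exp\sum_jV(x_j)$. The total weight is $W_m=\langle e^{V/2},T^{m-1}e^{V/2}\rangle$. For $m\le2n$ no path wraps around the torus, so

$$\mathbf EW_m=L^2e^{\zeta m/2n}Z_m(\zeta m/n).\tag{4.1}$$

Let $\mathbf Q$ be the joint law of $V$ and $(x_1,\dots,x_n)$ obtained by normalizing these weights. Under $\mathbf Q$, the path has the same increments in law as $(S_1,\dots,S_n)$ under $\mathbb P_{n,\zeta}$. Given the path, $V$ is the original field shifted by $\zeta/n$ times the local time. Hence

$$\mathcal G=\{\|V\|_\infty\le\zeta+1\}\quad\text{and}\quad\mathcal G'=\mathcal G\cap\{\min V\ge-n^{-2/5}\}$$

satisfy $\mathbf Q(\mathcal G^c)\le Ce^{-cn}$ and $\mathbf Q(\mathcal G')\to1$.

The normalized Perron vector of $T$ takes values in $[0,1]$. So on $\mathcal G$,

$$ce^{m\Lambda}\le W_m\le CL^2e^{m\Lambda}.\tag{4.2}$$

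We also need the standard localization estimate. For $C\le s\le L/2$, cover the torus by $O(L^2/s^2)$ boxes $D_i$ of side $s$. Choose $\chi_i\ge0$ supported in $D_i$, with $\sum_i\chi_i^2=1$ and $\sum_i(\chi_i(x)-\chi_i(y))^2\le C|x-y|^2/s^2$. For $f\ge0$ we then have $\sum_i\langle\chi_if,T\chi_if\rangle\ge(1-Cs^{-2})\langle f,Tf\rangle$. Thus, for every subset $A$ of the torus,

$$\Lambda_A\le\max_i\Lambda_{A\cap D_i}+Cs^{-2}.\tag{4.3}$$

### 4.2. Free energy

For a fixed box $D$, the finite-dimensional Laplace method and (2.2) give $\mathbf Ee^{n\Lambda_D}=e^{nF_D+o(n)}$. This remains true when the expectation is restricted to $\mathcal G$, because the maximizers $\zeta\mu$ are bounded by $\zeta$. Together with (4.1)–(4.3), this shows that $n^{-1}\log Z_n\to F$.

### 4.3. The diffusive phase

First suppose that the walk has period two. Then $B_n$ is the sum of the self-intersection counts at even and at odd times. Each count belongs to the two-step walk, which is strongly aperiodic on a sublattice of index two and has the same $\zeta_*$ in a basis of that sublattice. So the upper bound in (1.1) holds for periodic walks too.

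The same splitting extends [BCR, Lemma 2.3], which says that $\sup_n\mathbb Ee^{c\bar B_n/n}<\infty$ for some $c>0$. Since $\mathbb EB_n=O(n\log n)$, this gives $F(c)=0$. Hence $\zeta_c>0$.

Let $\zeta'<\zeta_c$. We claim that

$$\mathbb P(\bar B_n\ge nb)\le e^{-\zeta'b}\qquad\text{for all }n\text{ and all }b\ge b_0(\zeta').$$

If not, there are violating pairs $(n,b)$ with $b\to\infty$, and necessarily $b\le n$. Along a subsequence, $b/n$ converges. A zero limit contradicts (1.1), because $\zeta'<\zeta_*$. A positive limit contradicts the Chebyshev bound $\mathbb P(\bar B_n\ge nb)\le e^{-\zeta_cb}Z_n(\zeta_c)=e^{-\zeta_cb+o(n)}$.

So for $\zeta<\zeta_c$, the variables $e^{\zeta\bar B_n/n}$ are bounded in $L^q$ for some $q>1$. Their means are at least $1$. Hölder's inequality and the central limit theorem now give $\mathbb E_{n,\zeta}|S_n|^2\asymp n$.

For simple random walk, the pair $(\sqrt{2/n}\,S_{\lfloor n\cdot\rfloor},\bar B_n/n)$ converges in law to Brownian motion together with $2\gamma$ (see [St, R, BrS]). Uniform integrability gives the stated scaling limit, and also

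$$\mathbb Ee^{\zeta\bar B_n/n}\to\mathbb Ee^{2\zeta\gamma}\qquad(\zeta<\zeta_c).\tag{4.4}$$

### 4.4. The collapsed phase

Let $F=F(\zeta)>0$. By (4.2), $\mathbf Q(\Lambda<F/2)\le Ce^{-cn}$.

Consider the event that $V\ge F/4$ at two sites whose $\ell^\infty$ distance exceeds $s$. On this event, each box $D_i$ misses one of the two sites. By (4.2), (4.3) and independence, the event has $\mathbf Q$-probability at most

$$Ce^{-cn}+\exp\big\{n\big(Cs^{-2}-F^2/(32\zeta)+o(1)\big)\big\}.$$

Fix $s$ large. Then, outside an event of exponentially small probability, $\mathcal G$ holds, $\Lambda\ge F/2$, and $V\le F/4$ off some box $D$ of side $2s+1$. Condition on such a $V$.

Paths that avoid $D$ have total weight at most $L^2e^{nF/4}$, which is exponentially small compared with $W_n$. Paths that first visit $D$ at time $1+i$ and last visit it at time $n-j$ have total weight at most

$$C|D|\,e^{(i+j)F/4}\,e^{(n-1-i-j)\Lambda}\le C'e^{-(i+j)F/4}\,W_n .$$

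For these paths $|x_n-x_1|\le r_0(i+j)+Cs$. Since $|S_n|\le r_0n$ always, a small exponential moment of $|S_n|$ is bounded uniformly in $n$. This completes the proof of Theorem 1. ∎

## 5. The critical point: lower bound

From now on the walk is simple. Put $\theta=\zeta_c/\pi<1$. Recall that $p_j(0,0)=\frac2{\pi j}+O(j^{-2})$ for even $j$, so that $\mathbb EB_n=\frac1\pi n\log n+O(n)$.

The exponent $3/2$ below counts three zero modes of the soliton: two translations and one dilation. This is the counting used in instanton calculations such as [BP]. We obtain it here as a mutual information.

**Proposition 5.1.** Let $R_0$ be large, with $n^{1/4}\le R_0\le\frac12\sqrt n$, and let $|\zeta-\zeta_c|\le AR_0^2/n$. Then

$$Z_n(\zeta)\ge c_A\,R_0^{2\zeta/\pi}\,(n/R_0^2)^{3/2}.$$

*Proof.* For $R\in[R_0,2R_0]$, put $u(x)=Q(x/R)$. Let $(x_j)_{j\le n}$ be the stationary chain with kernel $q(x,y)=p(x,y)u(y)/Pu(x)$ and reversible law $\mu\propto uPu$.

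The soliton decays exponentially and satisfies $|\partial^\alpha Q|\le C_\alpha Q$. Hence, uniformly in $x$,

$$Pu/u=1+\frac{1-u^2}{4R^2}+O(R^{-4}).$$

So both $I=\sum\mu\log(u/Pu)$ and $\frac{\zeta_c}2N=\frac{\zeta_c}2\sum\mu^2$ equal $\frac1{4R^2}+O(R^{-4})$.

For even $j$ we have $q^j(x,x)\ge e^{-Cj/R^2}p_j(0,0)$. We also have $q^j(x,x)\ge2\mu(x)$, from the eigenvalues $\pm1$. Use the first bound for $j\le R^2$ and the second for $j>R^2$. The expected number of self-intersections of the chain is then at least $\frac n\pi\log R^2+\frac{n^2}2N-Cn$.

Now choose $R$ uniformly among the integers of $[R_0,2R_0]$. Let $\Theta=(R,x_1)$, and let $\Upsilon$ be the sequence of increments. The relative entropy of $\Upsilon$ with respect to simple random walk is $(n-1)\mathbb EI-\mathcal I(\Theta;\Upsilon)$. The Gibbs variational principle gives

$$\log Z_n(\zeta)\ge\frac\zeta\pi\log R_0^2+\mathcal I(\Theta;\Upsilon)-C_A .\tag{5.1}$$

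It remains to estimate $\Theta$ from $\Upsilon$. The measure $Q^2dx$ satisfies a Poincaré inequality, because $Q$ is the ground state of $-\Delta-Q^2$ with an isolated eigenvalue. Apply this inequality to bilinear interpolations of lattice functions, noting that $Q(\cdot/R)$ varies by a bounded factor on each cell. It follows that $q$ has spectral gap at least $c/R^2$ below the eigenvalue $1$. Therefore

$$\operatorname{Var}\Big(\frac1n\sum_jf(x_j)\Big)\le\frac{CR^2}n\operatorname{Var}_\mu f .$$

Let $\bar x=\frac1n\sum_jx_j$, $\sigma=R_0^2/\sqrt n\in[1,R_0]$, and $m_2=\int|y|^2Q^2/\int Q^2$. The law $\mu$ is centred, with second moment $m_2R^2+O(1)$. Thus

$$\mathbb E|\bar x|^2\le C\sigma^2,\qquad\mathbb E\Big|\frac1n\sum_j|x_j-\bar x|^2-m_2R^2\Big|\le CR_0\sigma .$$

Both $x_1-\bar x$ and $\frac1n\sum_j|x_j-\bar x|^2$ are functions of $\Upsilon$. So $\Theta\in\mathbb Z^3$ can be estimated from $\Upsilon$ with mean error $O(\sigma)$, which implies $H(\Theta\mid\Upsilon)\le3\log\sigma+C$. Also $H(\Theta)\ge3\log R_0-C$. Hence $\mathcal I(\Theta;\Upsilon)\ge\frac32\log(n/R_0^2)-C$, and (5.1) finishes the proof. ∎

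Taking $R_0=n^{1/4}$ gives, for $\zeta=\zeta_c+O(n^{-1/2})$,

$$Z_n(\zeta)\ge c\,n^{3/4+\theta/2}.\tag{5.2}$$

*Proof of Corollary 4.* Take $\zeta=\zeta_c-\epsilon$ and $R_0=\sqrt{\epsilon n}$. By (4.4), $\mathbb Ee^{2\zeta\gamma}\ge c\,\epsilon^{\zeta/\pi-3/2}$. This diverges as $\epsilon\to0$, while $\mathbb Ee^{2\zeta\gamma}\le1+\mathbb Ee^{2\zeta_c\gamma}$. ∎

## 6. The critical point: upper bound

Throughout this section $\zeta=\zeta_c+O(n^{-1/2})$, and we use the notation of Section 4.1.

### 6.1. A sharp eigenvalue tail

We use two known results.

**Gaussian suprema** [Bor, Kwa]. Suppose that a centred Gaussian process has variances at most $\sigma^2$ and expected supremum $m<1$. Then

$$\mathbf P(\sup\ge1)\le\frac\sigma{1-m}\exp\Big(-\frac{(1-m)^2}{2\sigma^2}\Big).\tag{6.1}$$

This is Gaussian isoperimetry, combined with the fact that the median of the supremum is at most its mean.

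**Stability of the Gagliardo–Nirenberg inequality** [CFL, Section 5]. For $\lambda>0$ and real $f\in H^1(\mathbb R^2)$, set

$$\|f\|_*^2=\lambda\|f\|_2^2+\tfrac14\|\nabla f\|_2^2,\qquad|f|_4=(2\zeta_c\lambda)^{1/4}\|f\|_4 .$$

Let $g_z$ be the positive multiple of $Q(2\sqrt\lambda(\cdot-z))$ with $\|g_z\|_*=1$. Then $\|g_z\|_2^2=1/(2\lambda)$. After rescaling, the theorem of Carlen, Frank and Lieb reads

$$|f|_4^2\le\|f\|_*^2-c\min_{a\in\mathbb R,\,z\in\mathbb R^2}\|f-ag_z\|_*^2,\tag{6.2}$$

with $c$ independent of $\lambda$.

**Proposition 6.1.** There is $c>0$ with the following property. For each $\epsilon>0$ there are $K,\lambda_0>0$ such that, for large $n$, every box $D$ of side at most $L/2$, and $K\log n\le b=n\lambda\le\lambda_0n$,

$$\mathbf P\big(\Lambda_D\ge\lambda,\ \min_DV\ge-n^{-2/5}\big)\le n^\epsilon L^2\lambda^{1-\theta}b^{1/2}e^{-b-cb^2/n}.$$

*Proof.* We choose $\epsilon$ small, then an auxiliary $\delta$ small, then $K$ large and $\lambda_0$ small. Unsubscripted constants $c,C$ do not depend on these choices. Regard $D$ as a subset of $\mathbb Z^2$, and set $V=0$ outside $D$.

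**Step 1: reduction to a Gaussian supremum.** Let $\hat p=\frac12(\cos k_1+\cos k_2)$. Define the Fourier multiplier

$$\omega=\min\Big\{2\,\frac{1-\hat p}{1+\hat p},\ 2\Big\}.$$

Then $\omega\asymp1-\hat p$. Near $0$, $\omega=\frac14|k|^2+\frac1{32}|k|^4-\frac1{48}(k_1^4+k_2^4)+O(|k|^6)$. So for small $k$,

$$\tfrac1{100}|k|^4\le\omega-\tfrac14|k|^2\le C|k|^4.\tag{6.3}$$

For real $u\in\ell^2(\mathbb Z^2)$, put $\|u\|_\lambda^2=\langle u,(\lambda+\omega)u\rangle$ and $X_u=\sum Vu^2$.

On the event in the proposition, the operator $T$ on $\ell^2(\mathbb Z^2)$ has an eigenvalue $e^{\Lambda'}\ge e^\lambda$, since $T-P$ has finite rank. Equivalently, $Pf=e^{\Lambda'-V}f$ for some nonzero $f\in\ell^2$. Put $u=(1+P)f\ne0$. Using $2\tanh(y/2)\le y+(y_-)^3/12$, we get

$$\langle u,\omega u\rangle\le2\langle u,(1-P)f\rangle=\sum2\tanh\Big(\frac{V-\Lambda'}2\Big)u^2\le\sum\big(V-\lambda+\lambda^3+n^{-1}\big)u^2 .$$

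Replacing $\lambda$ by $\lambda-\lambda^3-n^{-1}$ changes $b$ by $b\lambda^2+1$, which the claimed bound absorbs. So it suffices to prove that bound for $\mathbf P(\sup_{\|u\|_\lambda=1}X_u\ge1)$.

**Step 2: a rough bound.** Define $|u|_4$ as above, using the $\ell^4$ norm. Then

$$\operatorname{Var}X_u=\frac\zeta{\zeta_c}\cdot\frac{|u\mathbf 1_D|_4^4}{2b}.\tag{6.4}$$

The Hausdorff–Young and Hölder inequalities give

$$|u|_4^4\le C\lambda\|u\|_\lambda^4\int_{\operatorname{supp}\hat u}(\lambda+\omega)^{-2}\,dk\le C\|u\|_\lambda^4.\tag{6.5}$$

Let $G=(\lambda+\omega)^{-1}$. Its kernel satisfies $|G(x)|\le G(0)$ and $\sum_xG(x)^2\le C/\lambda$. Moreover,

$$\ell:=\zeta G(0)=\theta\log(1/\lambda)+O(1).$$

We claim that $\Xi=\sup_{\|u\|_\lambda\le1}|X_u|$ satisfies

$$\mathbf E\,\Xi\le C\sqrt{(\log n)/b}\le CK^{-1/2}.\tag{6.6}$$

Restrict $V$ to a box $D'$ of side $\lambda^{-1/2}$. The corresponding supremum is $\|G^{1/2}V\mathbf 1_{D'}G^{1/2}\|$. By Wick's formula, its fourth moment is at most

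$$\mathbf E\operatorname{tr}(V\mathbf 1_{D'}G)^4\le\frac{\zeta^2}{n^2}\sum_{x,y\in D'}\big(2G(0)^2G(x-y)^2+G(x-y)^4\big)\le\frac{C\log^2n}{b^2}.$$

By (6.4) and (6.5), this supremum has Gaussian concentration with variance parameter $C/b$. So its maximum over $O(n^2)$ boxes has mean $O(\sqrt{(\log n)/b})$. With the cutoffs of Section 4.1 we have $X_u=\sum_iX_{\chi_iu}$ and $\sum_i\|\chi_iu\|_\lambda^2\le C\|u\|_\lambda^2$. This proves (6.6).

**Step 3: the variance near its maximum.** Let $M=\lambda^{-\epsilon}$. For $\|u\|_\lambda=1$, write $u=u_0+u_1$, where $u_0$ contains the frequencies $|k|\le M\sqrt\lambda$. Put $h=\|u_1\|_\lambda$. By (6.5), $|u_1|_4\le CM^{-1/2}h$.

Identify $u_0$ with its band-limited extension to $\mathbb R^2$. The lattice sums of $u_0^2$ and $u_0^4$ equal the corresponding integrals. Let $ag_z$ attain the minimum in (6.2) for $u_0$, and put $d=\|u_0-ag_z\|_*$. By (6.2) and (6.3),

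$$|u_0|_4^2\le1-h^2-cd^2-\tfrac1{100}\|\Delta u_0\|_2^2 .\tag{6.7}$$

We have $a^2=\|u_0\|_*^2-d^2$ and $\|\Delta u_0\|_2^2\le C(\lambda+d^2)$. Hence

$$0\le1-a^2\le C(d^2+h^2+\lambda).\tag{6.8}$$

Let $\bar g_z$ be $g_z$ smoothly truncated to the frequencies $|k|\le M\sqrt\lambda/4$. Since $Q$ is a Schwartz function, $\|g_z-\bar g_z\|_*\le\lambda^2$ when $\lambda_0$ is small.

Call $u$ *near* if $d\le\delta$, $h\le\delta$ and $\operatorname{dist}(z,D)\le L$. Otherwise call it *far*.

Every far $u$ satisfies $|u\mathbf 1_D|_4\le1-c\delta^2$. If $\max(d,h)>\delta$, this follows from (6.7). If not, it follows from the decay of $\bar g_z$. By (6.1) and (6.6), far functions therefore contribute probability at most $e^{-(1+c\delta^2)b}$, which is within the claimed bound.

Now let $u$ be near. Then $|u_0|_4\ge\frac12$ and $\|\Delta u_0\|_2^2\ge\|\nabla u_0\|_2^4/\|u_0\|_2^2\ge c\lambda$. Also $\sum\bar g_z^3u_1=0$, because the Fourier supports are disjoint. Expanding the fourth power gives

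$$|u|_4^4\le|u_0|_4^4+CM^{-1/2}(d+h+\lambda^2)h .$$

Together with (6.7), this yields

$$|u|_4^2\le1-(1-\epsilon)h^2-cd^2-c\lambda.\tag{6.9}$$

**Step 4: summation over cells.** Partition the near functions into cells. A cell is specified by integers $i,j\ge0$, with

$$i\le d\sqrt b<i+1,\qquad j\le h\sqrt b<j+1,$$

and by a square of side $(\lambda b)^{-1/2}$ containing $z$. There are $O(L^2\lambda b)$ such squares.

Fix a nonempty cell, and let $g=\bar g_{z_0}$, where $z_0$ is the centre of its square. Every $u$ in the cell has the form $u=ag+v+u_1$. Here $v$ has frequencies $|k|\le M\sqrt\lambda$, and $\|v\|_\lambda\le C\big((i+1)b^{-1/2}+\lambda^2\big)$. Thus

$$X_u=X_g+(a^2-1)X_g+2a\langle Vg,u_1\rangle+2a\langle Vg,v\rangle+X_{v+u_1}.$$

The first term is fixed and centred. The second and the last are controlled by (6.6) and (6.8). For the third,

$$\mathbf E\sup_{\|f\|_\lambda\le1}\langle Vg,f\rangle^2=\mathbf E\langle Vg,GVg\rangle\le\frac\zeta nG(0)\|g\|_2^2\le\frac\ell{2b}.$$

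For the fourth, the same calculation applies with $G$ restricted to $|k|\le M\sqrt\lambda$. This replaces $\ell$ by $C\log M\le C\epsilon\ell$. So the expected supremum $m$ over the cell satisfies

$$0\le bm\le\sqrt{2\ell}\,(j+1)+C\sqrt{\epsilon\ell}\,(i+1)+\epsilon(i^2+j^2+1+b\lambda).$$

In particular $m\le\frac12$.

By (6.9), $|u|_4^2\le1-\varrho$ on the cell, where $b\varrho=(1-\epsilon)j^2+ci^2+cb\lambda$. Our choices ensure $\varrho\le\epsilon/2$, so

$$\Big(\frac{1-m}{1-\varrho}\Big)^2\ge1+2\varrho-2(1+\epsilon)m .$$

Apply (6.1) and (6.4). The factor $\zeta/\zeta_c$ changes the exponent by $O(b/\sqrt n)\le\epsilon b\lambda+O_\epsilon(1)$. The cell therefore contributes probability at most

$$C_\epsilon\,b^{-1/2}e^{-b-cb\lambda}\exp\Big(-2(1-C\epsilon)j^2+2(1+\epsilon)\sqrt{2\ell}\,(j+1)-ci^2+C\sqrt{\epsilon\ell}\,(i+1)\Big).$$

The maximum of $-2j^2+2\sqrt{2\ell}\,j$ is $\ell$. So the last exponential, summed over $i$ and $j$, is at most $C_\epsilon e^{(1+C\epsilon)\ell}\le C_\epsilon n^{C\epsilon}\lambda^{-\theta}$. Multiply by the number of squares and rename $\epsilon$. ∎

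### 6.2. Proof of Theorem 3

Fix a small $\epsilon>0$, and take $K\ge50$ and $\lambda_0$ from Proposition 6.1. Since $\mathbf Q(\mathcal G')\to1$, (4.1) gives $Z_n\asymp L^{-2}\mathbf E[W_n;\mathcal G']$. We split this expectation according to the size of $\Lambda$.

**Small eigenvalues: $n\Lambda\le2K\log n+1$.** Choose an odd $m=n(1-\epsilon/(2K))+O(1)$. The spectral theorem gives $W_n\le e^{(n-m)\Lambda}W_m\le Cn^\epsilon W_m$. The coupling $\zeta m/n$ stays a fixed distance below $\zeta_c$. By (4.1) and Theorem 1, this range contributes at most $C_\epsilon n^{\theta+\epsilon}$ to $Z_n$. That is negligible compared with (5.2).

**Large eigenvalues: $\Lambda\ge\lambda_0$.** Put $m=\lceil(1+\tau)n\rceil$. By (4.2), $W_n\le CL^2e^{-\tau\lambda_0n}W_m$. By Theorems 1 and 2, $\mathbf EW_m\le e^{C\tau^2n+o(n)}$. For small $\tau$, this range contributes an exponentially small amount.

**Intermediate eigenvalues.** For an integer $b=n\lambda\in[2K\log n,\lambda_0n]$, let

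$$\mathcal A_b=\mathcal G'\cap\{b\le n\Lambda<b+1\}.$$

By (4.3) with $s=L/2$ and Proposition 6.1,

$$\mathbf P(\mathcal A_b)\le Cn^\epsilon L^2\lambda^{1-\theta}b^{1/2}e^{-b-cb^2/n}.\tag{6.10}$$

We next show that the potential has only one deep well. Take $s$ to be a large multiple of $\lambda^{-1/2}$, so that the error in (4.3) is at most $\lambda/12$. By independence and Proposition 6.1, the probability that $\mathcal G'$ holds and two disjoint boxes $D_i$ both have $\Lambda_{D_i}\ge2\lambda/3$ is at most $Cn^{12}e^{-4b/3}$. Multiplied by $Ce^b$ and summed over $b$, this is $o(1)$. We may therefore discard this event.

On the rest of $\mathcal A_b$, some box has $\Lambda_{D_i}\ge11\lambda/12$. Let $D^*$ be the union of the boxes that meet it, and let $A$ be the complement of $D^*$. Then $\operatorname{diam}D^*\le C\lambda^{-1/2}$, and (4.3) gives $\Lambda_A\le3\lambda/4$.

Paths that avoid $D^*$ have total weight at most $CL^2e^{3b/4}=o(e^b)$.

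Let $r=\lceil\lambda^{-1/2}\log^2n\rceil$. Suppose that a path visits both $D^*$ and a site at graph distance more than $r$ from it. The path then contains a stretch in $A$, of some length $m$, whose endpoints are at distance at least $r$. Carne's bound [Ca] holds for any self-adjoint nearest-neighbour operator, and gives

$$T_A^m(x,y)\le2e^{m\Lambda_A}e^{-\operatorname{dist}(x,y)^2/(2m)}.$$

Sum over the times and endpoints of the stretch, and bound the other two pieces of the path using $\|T\|$. The total weight of such paths is at most

$$n^Ce^b\max_me^{-\lambda m/4-r^2/(2m)}\le n^Ce^be^{-r\sqrt{\lambda/2}}=o(e^b).$$

All remaining paths stay within distance $r$ of $D^*$, and their total weight is at most $Cr^2e^b$. Since $W_n\ge ce^b$, we reach two conclusions, uniformly in $b$:

- $W_n\le C\lambda^{-1}e^b\log^4n$.
- Given $V$, the path has diameter $O(r)$ with probability $1-o(1)$.

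By the first conclusion and (6.10), the level $b$ contributes to $Z_n$ at most

$$n^{\theta+2\epsilon}\,b^{1/2-\theta}\,e^{-cb^2/n}.\tag{6.11}$$

**The partition function.** The sum of (6.11) over $b$ is $O(n^{3/4+\theta/2+2\epsilon})$. Together with (5.2), this gives $Z_n=n^{3/4+\theta/2+o(1)}$.

**The diameter and $B_n$.** Fix a small $\eta>0$, and take $\epsilon<\eta/8$. The levels $b\le n^{1/2-\eta}$ contribute $O(n^{3/4+\theta/2+2\epsilon-\eta/2})$, which is $o(Z_n)$ by (5.2). So $\Lambda\ge n^{-1/2-\eta}$ with $\mathbf Q$-probability tending to one. By the second conclusion, $\max_k|S_k|\le n^{1/4+\eta}$ with probability tending to one.

The estimate for $Z_n$ holds throughout the window $\zeta_c+O(n^{-1/2})$. Hence

$$\mathbb E_{n,\zeta}\exp(B_n/n^{3/2})=Z_n(\zeta+n^{-1/2})/Z_n(\zeta)=n^{o(1)}.$$

So $B_n\le n^{3/2}\log n$ with probability tending to one.

Finally, Cauchy–Schwarz applied to the local times gives

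$$(2B_n+n)\big(2\max_{k\le n}|S_k|+1\big)^2\ge n^2 .$$

The upper bound on each of $B_n$ and $\max_k|S_k|$ thus implies the matching lower bound on the other. This proves Theorem 3. ∎
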